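\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\pp}{\mathfrak p}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\fib}{\operatorname{fib}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm-no}{Theorem}
\newtheorem*{cor-no}{Corollary}
\newtheorem*{conj-no}{Conjecture}

\begin{document}

\title[Arnold's conjecture on linked spheres]{Slow manifolds, multipliers and Arnold's conjecture on linked spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a ball $B\subset\R^n$, we consider Hamiltonian diffeomorphisms of $\T^n\times B$ under which every boundary sphere $\{q\}\times\partial B$ is linked with its image. Arnold conjectured in 1965, as an extension of the Poincar\'e--Birkhoff theorem, that such a map has at least $2^n$ fixed points counted with multiplicity. We disprove this. For the round ball and large $n$ there are real analytic examples with at most $1.998^n$ fixed points, all nondegenerate. For every $n\ge2$ there is a smooth convex $B$ and an example with no fixed point. The proofs treat $q$ as a slow variable and use a multiplier to move unwanted parts of the slow manifold out of the domain. For the round ball we also use a construction in stable homotopy theory.
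\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $B\subset\R^n$ be a compact domain diffeomorphic to a closed ball, and let $\Omega=\T^n\times B$, where $\T^n=\R^n/\Z^n$. A diffeomorphism $\phi$ of $\Omega$ is \emph{globally canonical} if it is homotopic to the identity and preserves the integral of $p\,dq$ over every loop. Fix a lift $(q,p)\mapsto(Q,P)$ of $\phi$ to $\R^n\times B$, and suppose that $Q\ne q$ whenever $p\in\partial B$. Then the sphere $\{q\}\times\partial B$ and its image are disjoint in $\R^n\times\partial B$. Their \emph{linking number} is the degree of the map
\[
\partial B\to S^{n-1},\qquad p\mapsto\frac{Q(q,p)-q}{|Q(q,p)-q|}.
\]
It does not depend on $q$. The boundary spheres are \emph{linked} with their images if it is not zero.

For $n=1$ this means that the boundary circles of an annulus turn in opposite directions, and the Poincar\'e--Birkhoff theorem gives two fixed points. Arnold proposed the following extension; see \cite{Ar65}, \cite[Problem 1965-3]{ArP} and \cite{Go}.

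\begin{conj-no}[Arnold]
If $\phi$ is globally canonical and the boundary spheres are linked with their images, then $\phi$ has at least $2^n$ fixed points, counted with multiplicity.
\end{conj-no}

We test the conjecture on the short-time flow of a function $H$ on $\Omega$. Its fixed points are the critical points of $H$. In the metric $\lambda^{-2}dq^2+dp^2$ the negative gradient flow of $H$ is
\begin{equation}\label{eq:fs}
p'=-\partial_pH,\qquad q'=-\lambda^2\,\partial_qH .
\end{equation}
For small $\lambda$ this is a fast-slow system, with \emph{slow manifold} $\mathcal C_H=\{\partial_pH=0\}$. The linking number is the degree of the projection $\mathcal C_H\to\T^n$, and the fixed points are the rest points of the slow equation on $\mathcal C_H$. So we need a slow manifold of nonzero degree with few rest points.

Our results are as follows. The precise versions are Theorems \ref{thm:round} and \ref{thm:convex}.

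\begin{thm-no}
Let $B$ be the round unit ball. For every $n\ge12100$ there is a real analytic Hamiltonian diffeomorphism of $\T^n\times B$ with linking number $1$ and fewer than $2^n$ fixed points, all nondegenerate. For all sufficiently large $n$ there is one with at most $1.998^n$ fixed points.
\end{thm-no}

\begin{thm-no}
For every $n\ge2$ there are a smooth convex body $B\subset\R^n$ and a Hamiltonian diffeomorphism of $\T^n\times B$ with linking number $1$ and no fixed point.
\end{thm-no}

\begin{cor-no}
Arnold's conjecture is false in every dimension $n\ge2$. For large $n$ it is false even for real analytic maps and the round ball.
\end{cor-no}

In both theorems the maps can be taken arbitrarily $C^\infty$-close to the identity. We have not tried to optimize the constants. We do not determine the least $n$ for which the conjecture fails on the round ball. Nor do we decide whether linking forces $n+1$ distinct fixed points on the round ball; the second theorem shows that it does not for general $B$.

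Functions and manifolds are smooth unless we say otherwise. The Hamiltonian flow of $H$ is that of $\dot q=\partial_pH$, $\dot p=-\partial_qH$.

\subsection{Outline}

Section \ref{sec:flow} reduces the problem to the construction of a function $H$. In Section \ref{sec:fold} we build a folded slow manifold on which the slow equation has no rest point, and prove the second theorem.

The remaining sections treat the round ball. In Section \ref{sec:mult} we start from a function on $\T^d\times\R^N$ whose critical set consists of points and of tori parallel to $\T^d$. By adjoining a multiplier we move the tori out of the domain. They then produce no fixed points, but they still determine the linking number. It remains to find such a function with far fewer than $2^d$ isolated critical points and a suitable signed number of tori. We solve this problem in stable homotopy theory in Section \ref{sec:filt}, and realize the solution by a function in Section \ref{sec:real}. Appendix \ref{app} contains two lemmas on counting cells.

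\subsection{Motivation}

No later proof depends on this subsection.

The note \cite{Ar65} is the origin of the Arnold conjectures. The bound $2^n$ on $\T^n\times B$ is known under boundary or twist conditions stronger than linking. Conley and Zehnder \cite{CZ} proved it for Hamiltonians that equal a nondegenerate quadratic form in $p$ near the boundary. Banyaga and Gol\'e \cite{BG} proved the conjecture for symplectic twist maps. Fonda and Ure\~na \cite{FU}, and then Fonda and Gidoni \cite{FG}, obtained the bound for Hamiltonian flows whose displacement $Q-q$ on the boundary avoids certain rays or cones. We know of no earlier proof or disproof under the linking condition alone for any $n\ge2$. The recent counterexample \cite{OA} concerns a different statement, the Morse number bound on closed symplectic manifolds. There the sum of the Betti numbers remains a lower bound, whereas our examples go below it.

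Our fast-slow language comes from the work of Schecter and Xu \cite{SX} on the Lagrange multiplier function $f+\eta\mu$. They rescale the metric in one direction and study two limits. In one, the dynamics is confined by a large parameter. In the other, it is described by a slow manifold with folds and by fast-slow orbits. We use a folded slow manifold in Section \ref{sec:fold}, and the function with a large parameter in Section \ref{sec:mult} resembles theirs in form. We do not need their gluing theorem, since we count only critical points. Their fast-slow orbits do suggest why the conjecture fails. Such an orbit can enter a critical torus, travel along it, and leave towards a critical point of higher index than the one it came from. The isolated critical points therefore need not generate a chain complex by themselves.

Several other ideas are borrowed. Iyengar and Walker \cite{IW} obtained complexes of rank less than $2^d$ by multiplying by a $2$-form on an exterior algebra; we use a $3$-form in a similar way. The fact that the sum of an object and an odd shift of it can be easier to build than the object itself is familiar from Thomason \cite{Th}. The cell counts follow the method of Wall \cite{Wa}. Critical points forced by a germ along the boundary were studied by Barannikov \cite{Ba}, and the realization of algebraic data by stabilized Morse functions by Damian \cite{Da}.

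\section{Short-time flows and the slow manifold of $H$}\label{sec:flow}

We consider functions $H:\Omega\to\R$ with the following properties.
\begin{enumerate}
\item[(A1)] For $p\in\partial B$, the vector $\partial_qH(q,p)$ is tangent to $\partial B$ at $p$.
\item[(A2)] $\partial_pH\ne0$ on $\T^n\times\partial B$.
\item[(A3)] All critical points of $H$ are nondegenerate.
\end{enumerate}
Let $\deg H$ be the degree of $\partial_pH(q,\cdot)/|\partial_pH(q,\cdot)|:\partial B\to S^{n-1}$. If $\partial_p^2H$ is invertible at the points of $\mathcal C_H$ over some $q$, then
\begin{equation}\label{eq:deg}
\deg H=\sum_{p:\,(q,p)\in\mathcal C_H}\operatorname{sign}\det\partial_p^2H(q,p).
\end{equation}

\begin{lem}\label{lem:flow}
Assume {\rm(A1)--(A3)}. For all small $\epsilon>0$, the time-$\epsilon$ map $\phi_\epsilon$ of the Hamiltonian flow of $H$ is a globally canonical diffeomorphism of $\Omega$ with linking number $\deg H$. Its fixed points are exactly the critical points of $H$, and they are nondegenerate.
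\end{lem}

\begin{proof}
By (A1) the Hamiltonian vector field $X_H$ is tangent to $\partial\Omega$, so its flow preserves $\Omega$. The Lie derivative of $p\,dq$ along $X_H$ is exact, so $\phi_\epsilon$ is globally canonical.

Lift the flow to $\R^n\times B$. The map $D_\epsilon=(\phi_\epsilon-\mathrm{id})/\epsilon$ descends to a map $\Omega\to\R^{2n}$, and it tends to $X_H$ in $C^1$ as $\epsilon\to0$. For small $\epsilon$, the fixed points of $\phi_\epsilon$ in $\Omega$ are the zeros of $D_\epsilon$. The zeros of $X_H$ are interior and nondegenerate, and $D_\epsilon$ vanishes at each of them. So for small $\epsilon$ it has no other zeros, and its derivative at each zero is invertible. Finally, $(Q-q)/\epsilon$ tends uniformly to $\partial_pH$. By (A2) the linking number is defined and equals $\deg H$.
\end{proof}

\section{A slow manifold without rest points}\label{sec:fold}

\begin{thm}\label{thm:convex}
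For every $n\ge2$ there are a smooth convex body $B\subset\R^n$ and a function $H$ on $\T^n\times B$ that satisfies {\rm(A1)--(A3)}, has $\deg H=1$, and has no critical point. Hence, for small $\epsilon>0$, the map $\phi_\epsilon$ has linking number $1$ and no fixed point.
\end{thm}

We first construct a folded curve in the slow manifold of a function of two variables. We then use a second momentum to remove the rest of that slow manifold.

\subsection{The folded curve}

\begin{lem}\label{lem:zigzag}
There are $\rho>0$, a function $g(q_1,p_1)$ on $\T^1\times\R$ equal to $p_1^2$ for $|p_1|\ge\rho$, and a closed curve $Z\subset\mathcal C_g=\{\partial_{p_1}g=0\}$ such that:
\begin{enumerate}
\item $Z$ is open in $\mathcal C_g$;
\item $\partial_{q_1}g>0$ on $Z$;
\item $Z$ has exactly one point over $q_1=0$, and $\partial_{p_1}^2g>0$ there.
\end{enumerate}
\end{lem}

\begin{proof}
Let $a(s)=s+\frac1\pi\sin2\pi s$. In $[0,1]$ its derivative vanishes at $\frac13$ and $\frac23$, and is negative exactly between them. Choose a positive $1$-periodic function $y$ with
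\[
y'(\tfrac13)<0,\qquad y'(\tfrac23)<0,\qquad\int_0^1ya'\,ds=0 .
\]
To obtain one, perturb the constant $1$ slightly so that the two inequalities hold, and then add a positive multiple of a bump function supported in $(\frac13,\frac23)$. The function $w(s)=\int_0^sya'$ is $1$-periodic. Choose $C$ so large that $Ca'^2-y'>0$ everywhere.

On the $(q_1,s)$-plane put $u=q_1-a(s)$ and
\[
g_0=w(s)+y(s)u+\tfrac C2a'(s)u^2 .
\]
Both $u$ and $g_0$ are invariant under $(q_1,s)\mapsto(q_1+1,s+1)$. With $p_1=s-q_1$ they become functions on $\T^1\times\R$, and $\partial_{p_1}=\partial_s$. Let $Z=\{u=0\}$, a closed curve. We compute
\[
\partial_sg_0=-u\left(Ca'^2-y'-\tfrac C2a''u\right).
\]
The second factor is positive near $Z$, which gives (1). Along $Z$ we have $dg_0=y\,dq_1$, which gives (2), and $\partial_s^2g_0=a'(Ca'^2-y')$. Since $|a(s)-s|<\frac13$ and $a'>0$ on $(-\frac13,\frac13)$, the only zero of $a$ is $s=0$. This gives (3). Let $g$ be any function that equals $g_0$ near $Z$ and $p_1^2$ for large $|p_1|$.
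\end{proof}

\subsection{Proof of Theorem \ref{thm:convex}}

The sets $Z$ and $Z'=\mathcal C_g\setminus Z$ are disjoint and compact, and they lie in $\{|p_1|<\rho\}$. Choose a function $\mu$ on $\T^1\times\R$ that vanishes near $Z$ and for $|p_1|\ge\rho$, and equals $2$ on $Z'$. Let $B$ be a smooth convex body with
\[
B\cap\{|p_1|\le\rho\}=[-\rho,\rho]\times\{p_2^2+\dots+p_n^2\le1\},
\]
and define
\[
H=g(q_1,p_1)+\big(p_2-\mu(q_1,p_1)\big)^2+p_3^2+\dots+p_n^2 .
\]
The vector $\partial_qH$ is parallel to the first axis, and it vanishes for $|p_1|\ge\rho$. So (A1) holds.

The equation $\partial_pH=0$ says that $(q_1,p_1)\in\mathcal C_g$, $p_2=\mu$, and $p_3=\dots=p_n=0$. Solutions over $Z'$ have $p_2=2$ and lie outside $\Omega$. Solutions over $Z$ have $p_2=0$ and lie in the interior of $\Omega$. So (A2) holds. At the latter solutions $\partial_{q_1}H=\partial_{q_1}g>0$, so $H$ has no critical point in $\Omega$. By \eqref{eq:deg} and Lemma \ref{lem:zigzag}(3), $\deg H=1$. The last statement of the theorem follows from Lemma \ref{lem:flow}. \qed

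\section{The multiplier function and the limit $\Lambda\to\infty$}\label{sec:mult}

Section \ref{sec:fold} used a cylindrical part of $\partial B$, along which $H$ may depend on $q$. For the round ball we construct functions that are independent of $q$ near the boundary.

Consider a function $G:\T^d\times\R^N\to\R$ with the following properties.
\begin{enumerate}
\item[(G1)] $G(q,p)=|p|^2$ outside a compact set.
\item[(G2)] The critical set of $G$ consists of $m$ nondegenerate points and finitely many tori $\T^d\times\{c_i\}$. For $p$ in a neighborhood $U_i$ of $c_i$, the function $G$ is a constant plus a nondegenerate quadratic form in $p-c_i$. This form is independent of $q$, and we denote its index by $e_i$.
\end{enumerate}

\begin{prop}\label{prop:mult}
Let $G$ satisfy {\rm(G1)} and {\rm(G2)}, and let $n=N+1\ge d$. For every $B\subset\R^n$ diffeomorphic to a ball there is a function $H$ on $\T^n\times B$ that is independent of $q$ near the boundary, satisfies {\rm(A1)--(A3)}, has exactly $2^{n-d}m$ critical points, and has
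\[
\deg H=1-\sum_i(-1)^{e_i}.
\]
\end{prop}

\begin{proof}
\emph{Step 1.} We enlarge the torus. Shrink the $U_i$ to disjoint balls. Let $\beta$ be a compactly supported function on $\T^d\times\R^N$ that equals $1$ near the $m$ isolated critical points and vanishes on every $\T^d\times U_i$. On $\T^n\times\R^N$ put
\[
G_1=G+\delta\beta\sum_{j=d+1}^n\cos2\pi q_j .
\]
The differential of $G$ has no zero on the support of $d\beta$. So for small $\delta>0$ the critical set of $G_1$ consists of $2^{n-d}m$ nondegenerate points and the tori $\T^n\times\{c_i\}$.

\emph{Step 2.} We adjoin a multiplier. Put $f(p)=|p|^2$ and $\mu=G_1-f$. Choose $\rho$ so that $\mu=0$ for $|p|\ge\rho$. Let $\eta(z)$ equal $1$ for $|z|\le\frac12$ and $0$ for $|z|\ge1$. On $\T^n\times\R^N\times\R$ define
\[
\mathcal F(q,p,z)=f(p)+\eta(z)\mu(q,p)+\Lambda z^2 .
\]
Take $\Lambda>\sup|\eta'|\cdot\sup|\mu|$. Then $\partial_z\mathcal F$ vanishes only at $z=0$, and near $z=0$ we have $\mathcal F=G_1+\Lambda z^2$. So the critical set of $\mathcal F$ is that of $G_1$, placed at $z=0$, and the isolated critical points remain nondegenerate.

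\emph{Step 3.} We remove the tori. Over the open set
\[
O=\{|p|>\rho\}\cup\{|z|>1\}\cup\bigcup_i\,(U_i\times\R)\subset\R^n,
\]
the function $\mathcal F$ is a function $h(p,z)$ independent of $q$. The critical points of $h$ are the points $(c_i,0)$. They are nondegenerate, of index $e_i$. No isolated critical point of $\mathcal F$ lies over $O$.

Let $D\subset\R^n$ be a large round ball. Near $\partial D$ we have $h=|p|^2+\Lambda z^2$. The half-lines $\{c_i\}\times[0,\infty)$ are disjoint and lie in $O$. Delete from $D$ thin neighborhoods of these half-lines, with closures in $O$, and round the corners. The resulting domain $B'$ is diffeomorphic to a ball. Its boundary lies in $O$ and contains no critical point of $h$. The critical points of $\mathcal F$ in $\T^n\times B'$ are exactly the $2^{n-d}m$ isolated ones. The gradient of $h$ has degree $1$ on $\partial D$. Its zeros in $D\setminus B'$ are the points $(c_i,0)$, with indices $(-1)^{e_i}$. So its degree on $\partial B'$ is $1-\sum_i(-1)^{e_i}$.

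Finally, choose an orientation preserving diffeomorphism $\psi:B\to B'$ and set $H(q,x)=\mathcal F(q,\psi(x))$. The degree is unchanged, because $D\psi:B\to GL_n^+(\R)$ is null-homotopic.
\end{proof}

\section{Filtrations with few cells}\label{sec:filt}

\subsection{Cells and blocks}

Fix $k\ge1$ and put $d=3k$. Let $\Gamma=\Z^d$, with generators $t_1,\dots,t_d$, and put $x_i=t_i-1$ and $R=\Z[\Gamma]$. A \emph{module} is a module spectrum over the commutative ring spectrum $\Sp[\Gamma]$ (see \cite{EKMM}) that is bounded below. An example is the suspension spectrum of a based space with a $\Gamma$-action. Tensor products are taken over $\Sp[\Gamma]$.

We write $H_*(E)$ for the integral homology of the underlying spectrum of $E$. It is a graded $R$-module, and it detects equivalences. For a prime $\pp\subset R$ with residue field $\kappa(\pp)$, put
\[
b_i(E;\pp)=\dim_{\kappa(\pp)}\pi_i\big(E\otimes\kappa(\pp)\big).
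\]

A \emph{cell of degree $a$} is the module $\Sigma^a\Sp[\Gamma]$. A \emph{block of degree $a$} is the module $\Sigma^a\Sp$, where $\Gamma$ acts trivially on $\Sp$. A \emph{filtration} of $E$ is a finite sequence $0=E_0\to E_1\to\dots\to E_r\simeq E$ in which every successive cone is a cell or a block. Cells will correspond to critical points, and blocks to critical tori. Since
\begin{equation}\label{eq:koszul}
\Sp\simeq\Sigma^\infty\R^d_+\simeq\bigotimes_{i=1}^d\cone\big(x_i:\Sp[\Gamma]\to\Sp[\Gamma]\big),
\end{equation}
a block of degree $a$ is built from $2^d$ cells, of degrees $a,\dots,a+d$.

Let $\mathcal T$ be the class of modules that have a filtration by blocks only. For $K\in\mathcal T$ let $\chi(K)$ be the Euler characteristic of $H_*(K)$. It is the \emph{signed number} of blocks, in which a block of degree $a$ counts $(-1)^a$. We will use repeatedly that a map $E\to E'$ is null if $E$ is built from cells of degree at most $a$ and $H_i(E')=0$ for $i\le a$.

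\begin{thm}\label{thm:filt}
The zero module has a filtration with at most $336\,d^2\,6^k$ cells in which the signed number of blocks is $-1$. All its cells and blocks have degrees in $[-8d,8d]$.
\end{thm}

Note that $2^d=8^k$. Here is a sketch of the proof. We construct an infinite tower of blocks in which most cells cancel, so that about $6^k$ remain in each high degree. Up to blocks, a long slice of this tower is the direct sum of its two ends. Four such ends can be joined by slices in two ways, and the two results differ by a signed number of blocks equal to $-1$.

\subsection{The tower}

Regard $S^3$ as the group $SU(2)$. Let $\sigma:\T^d=(\T^3)^k\to S^3$ be the product, in this group, of degree one maps from the $k$ factors. The generator of $H^3(S^3)$ is primitive, so it pulls back to $\theta=\theta_1+\dots+\theta_k$, where $\theta_i$ is the top class of the $i$th factor. Let $X\to\T^d$ be the pullback by $\sigma$ of the Moore path fibration of $S^3$, and let $\widetilde X$ be the pullback of $X$ to $\R^d$. Put $Y=\Sigma^\infty\widetilde X_+$.

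\begin{lem}\label{lem:tower}
The module $Y$ has the following properties.
\begin{enumerate}
\item $H_*(Y)=\Z[u]$ with $\deg u=2$, and $\Gamma$ acts trivially on it. Hence $Y[x_i^{-1}]\simeq0$ for each $i$.
\item There is a map $v:\Sigma^2Y\to Y$ whose cone is $\Sp$.
\item For $i>d$ and every $\pp$ we have $b_i(Y;\pp)\le6^k$. For $\pp=(0)$ we have $b_i(Y;\pp)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The monoid $\Omega S^3$ acts on $\widetilde X$ on the right, commuting with $\Gamma$ and with the projection to $\R^d$. The orbit of a point gives an equivalence $\Omega S^3\simeq\widetilde X$. So $H_*(Y)$ is free of rank one over the Pontryagin ring $H_*(\Omega S^3)=\Z[u]$, with a generator in degree zero. The group $\Gamma$ fixes this generator, and (1) follows.

The generator $S^2\to\Omega S^3$ gives an equivariant map $\widetilde X\times S^2\to\widetilde X$. Restrict it stably to the summand $\Sigma^2Y$ to define $v$. Then $v$ induces multiplication by $u$, and its composite with $Y\to\Sigma^\infty\R^d_+$ is null. The induced map $\cone(v)\to\Sp$ is a homology isomorphism. This proves (2).

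If some $x_j\notin\pp$, then $Y\otimes\kappa(\pp)\simeq0$ by (1). Otherwise $\Gamma$ acts trivially on $\kappa=\kappa(\pp)$, and $b_i(Y;\pp)=\dim H_i(X;\kappa)$. The Serre spectral sequence of $X\to\T^d$ is a module over $\kappa[u]$. It has $E^3=H_*(\T^d;\kappa)[u]$ and
\[
d^3(a\,u^j)=\pm(a\cap\theta)\,u^{j+1}.
\]
The complex $(H_*(\T^d;\kappa),\cap\,\theta)$ is the tensor product of $k$ copies of $H_*(\T^3;\kappa)$. In each copy the differential maps $H_3$ isomorphically to $H_0$ and is otherwise zero. So the homology of this complex has total dimension $6^k$. In a total degree $i>d$ only terms with $j\ge1$ occur. There $E^4$ has dimension at most $6^k$, which proves (3).
\end{proof}

\begin{lem}\label{lem:skeleton}
There are a module $A$, built from finitely many cells of degrees $0,\dots,d$, and a map $A\to Y$ whose cone $W$ satisfies $H_i(W)=0$ for $i\le d$ and $b_i(W;\pp)\le3\cdot6^k$ for all $i$ and $\pp$.
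\end{lem}

\begin{proof}
Apply Lemma \ref{lem:kill} to $Y$ successively in degrees $0,\dots,d$. The cells used form $A$. For $i\ge d+2$ we have $b_i(W;\pp)=b_i(Y;\pp)\le6^k$. Let $r(\pp)$ and $c=\max r+d+1$ be the quantities of that lemma in the last step. Then
\[
b_{d+1}(W;\pp)=b_{d+1}(Y;\pp)+c-r(\pp).
\]
By the first statement of Lemma \ref{lem:kill}, applied to $W$, the left side is smallest at $\pp=(0)$. With Lemma \ref{lem:tower}(3) this gives $r(\pp)\le r((0))+6^k$, so $c\le r((0))+6^k+d+1$. Since also $r(\pp)\ge r((0))$, we obtain $b_{d+1}(W;\pp)\le2\cdot6^k+d+1\le3\cdot6^k$.
\end{proof}

\subsection{Slices}

Write $E\sim_\delta E'$ if there is a module with maps to $E$ and to $E'$ whose cones $K$ and $K'$ lie in $\mathcal T$ and satisfy $\chi(K')-\chi(K)=\delta$. The number $\delta$ is additive under direct sums. It changes sign under suspension, and when $E$ and $E'$ are exchanged. Moreover,
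\[
E\sim_\delta E'\ \text{ and }\ E'\sim_{\delta'}E''\quad\text{imply}\quad E\sim_{\delta+\delta'}E'' .
\]
To see this, take the homotopy pullback of the two maps to $E'$. Pullback does not change cones. So the new cones are extensions of the old ones, and are filtered by the same blocks.

\begin{prop}\label{prop:slice}
For every $j\ge d$ there is a module $P_j$, built from at most $28j^26^k$ cells of degrees in $[d+1,d+2j]$, such that
\[
\Sigma A\oplus\Sigma^{2j}A\ \sim_j\ P_j .
\]
The blocks in this relation have degrees in $[-d,d+2j+1]$.
\end{prop}

\begin{proof}
\emph{Step 1.} Let $Y_j$ be the cone of $v^j:\Sigma^{2j}Y\to Y$. By Lemma \ref{lem:tower}(2) it is filtered by one block in each of the degrees $0,2,\dots,2j-2$. So $\chi(Y_j)=j$, and $\Sigma^{-1}Y_j$ is built from cells of degree at most $2j+d-3$. The connecting map $\Sigma^{-1}Y_j\to\Sigma^{2j}Y$ therefore becomes null in $\Sigma^{2j}W$, and lifts to $\Sigma^{2j}A$. Let $A_j$ be the cone of a lift. It is built from finitely many cells of degrees in $[0,d+2j]$, and there are cofibre sequences
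\begin{equation}\label{eq:Aj}
\Sigma^{2j}A\to A_j\to Y_j,\qquad A_j\to Y\to\Sigma^{2j}W .
\end{equation}
The first one shows that $\Sigma^{2j}A\sim_jA_j$.

\emph{Step 2.} We lift $A\to Y$ to $A_j$ through a module in $\mathcal T$. For $s\ge1$ put
\[
F_s=\bigotimes_{i=1}^d\fib\big(x_i^s:\Sp[\Gamma]\to\Sp[\Gamma]\big).
\]
By \eqref{eq:koszul}, $F_s$ is filtered by $s^d$ blocks of degree $-d$. These modules map compatibly to $\Sp[\Gamma]$, and their colimit is
\[
F_\infty=\bigotimes_{i=1}^d\fib\big(\Sp[\Gamma]\to\Sp[\Gamma][x_i^{-1}]\big).
\]
By Lemma \ref{lem:tower}(1), the map $F_\infty\otimes Y\to Y$ is an equivalence. The homology of $F_\infty\otimes\Sigma^{2j}W$ vanishes in degrees at most $2j$, and $d\le2j$. By the second sequence in \eqref{eq:Aj}, the map $A\to Y\simeq F_\infty\otimes Y$ lifts to $F_\infty\otimes A_j$. Since $A$ has finitely many cells, the lift factors through $L=F_s\otimes A_j$ for some $s$. The module $L$ is filtered by blocks of degrees in $[-d,d+2j]$. We have obtained maps
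\[
A\xrightarrow{\ \alpha\ }L\xrightarrow{\ \gamma\ }A_j
\]
such that $\iota=\gamma\alpha$ lifts $A\to Y$. Define $P_j=\cone(\iota)$.

\emph{Step 3.} Let $C$ be the cone of $(\alpha,\iota):A\to L\oplus A_j$. Projection to $A_j$ induces a map $C\to P_j$ with fibre $L$. The automorphism $(l,a)\mapsto(l,a-\gamma l)$ of $L\oplus A_j$ carries $(\alpha,\iota)$ to $(\alpha,0)$. So $C\simeq\cone(\alpha)\oplus A_j$, and there is also a map $C\to\Sigma A\oplus A_j$ with fibre $L$. Hence $\Sigma A\oplus A_j\sim_0P_j$. Together with Step 1, this gives the required relation.

\emph{Step 4.} The module $P_j$ is built from finitely many cells of degree at most $d+2j$. The octahedral axiom for $A\to A_j\to Y$ gives a cofibre sequence
\[
P_j\to W\to\Sigma^{2j}W .
\]
So $H_i(P_j)=0$ for $i\le d$, and $b_i(P_j;\pp)\le6\cdot6^k$ for all $i$ and $\pp$. By Lemma \ref{lem:count}, $P_j$ can be built from at most
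\[
2j\,(2j\cdot6\cdot6^k+2d+2)\le28j^26^k
\]
cells of degrees in $[d+1,d+2j]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:filt}}

Put
\begin{gather*}
M=\Sigma A\oplus\Sigma^{2d}A\oplus\Sigma^{4d-1}A\oplus\Sigma^{6d-2}A,\\
P=P_d\oplus\Sigma^{4d-2}P_d,\qquad P'=P_{3d-1}\oplus\Sigma^{2d-1}P_d .
\end{gather*}
Pair the first summand of $M$ with the second, and the third with the fourth. Proposition \ref{prop:slice} gives $M\sim_{2d}P$, because the shift $4d-2$ is even. Now pair the first summand with the fourth, and the second with the third. The shift $2d-1$ is odd and $(3d-1)-d=2d-1$, so $M\sim_{2d-1}P'$. Therefore $P\sim_{-1}P'$. This means that there are cofibre sequences
\[
\Sigma^{-1}K\to E\to P,\qquad E\to P'\to K',
\]
with $K,K'\in\mathcal T$ and $\chi(K')-\chi(K)=-1$.

Consider the sequence
\[
0\to\Sigma^{-1}K\to E\to P'\to0 .
\]
Its successive cones are $\Sigma^{-1}K$, $P$, $K'$ and $\Sigma P'$. Refine it by pulling back the block filtrations of $\Sigma^{-1}K$ and $K'$ and the cell filtrations of $P$ and $\Sigma P'$. The result is a filtration of the zero module. Its signed number of blocks is $-\chi(K)+\chi(K')=-1$. Its number of cells is at most $28(3d^2+9d^2)6^k=336\,d^26^k$. The bounds in Proposition \ref{prop:slice} and the shifts above place all degrees in $[-8d,8d]$. \qed

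\section{The round ball}\label{sec:real}

\subsection{Realization of a filtration}

We use general position, isotopy extension and the uniqueness of tubular neighborhoods, as in \cite{Hi}. We also use the $s$-cobordism theorem \cite{Ke} together with the vanishing of the Whitehead group of $\Z^d$ \cite{BHS}. They imply that a compact $h$-cobordism of dimension at least $6$ with fundamental group $\Z^d$ is a product.

\begin{prop}\label{prop:real}
Let $0=E_0\to\dots\to E_r\simeq0$ be a filtration with $m$ cells and with all degrees in $[-8d,8d]$. For every $N\ge72d$ there is a function $G$ on $\T^d\times\R^N$ that satisfies {\rm(G1)} and {\rm(G2)} and has $m$ isolated critical points. It has one critical torus of index $0$, and one of index $26d+a$ for each block of degree $a$.
\end{prop}

\begin{proof}
A tilde denotes the preimage in $\R^d\times\R^N$. Let $V_0$ be the product of $\T^d$ with the unit ball. We construct compact codimension zero submanifolds $V_0\subset V_1\subset\dots\subset V_r$ of $\T^d\times\R^N$ such that
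\begin{equation}\label{eq:ind}
\Sigma^\infty(\widetilde V_i/\widetilde V_0)\simeq\Sigma^{26d}E_i .
\end{equation}
Let $a$ be the degree of the $i$th cone, and put $e=26d+a\in[18d,34d]$. Put $\Theta=\T^d$ and $\widetilde\Theta=\R^d$ if this cone is a block. Put $\Theta=\mathrm{pt}$ and $\widetilde\Theta=\Gamma$ if it is a cell. The manifold $V_i$ will be obtained from $V_{i-1}$ by attaching a thickened copy of $\Theta\times D^e$. In particular, every $V_i$ has a spine of dimension at most $35d$, and $\widetilde V_i/\widetilde V_0$ is $(18d-1)$-connected.

\emph{Step 1: the attaching map.} Suppose $V=V_{i-1}$ has been constructed. The module $\Sigma^{26d}E_i$ is the cone of a map
\[
\Sigma^\infty(\widetilde\Theta_+\wedge S^{e-1})\to\Sigma^\infty(\widetilde V/\widetilde V_0).
\]
The space $\widetilde\Theta_+\wedge S^{e-1}$ is a based free $\Gamma$-complex of dimension at most $35d-1\le2(18d-1)$. By the Freudenthal theorem and obstruction theory, this map comes from an equivariant map of spaces. Since $\widetilde V_0$ is contractible, $\widetilde V\to\widetilde V/\widetilde V_0$ is a weak equivalence. So the map lifts, up to equivariant homotopy, to an equivariant map $\widetilde\Theta\times S^{e-1}\to\widetilde V$. This descends to a map $\Theta\times S^{e-1}\to V$. Attaching $\Theta\times D^e$ along it gives a space that satisfies \eqref{eq:ind}.

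\emph{Step 2: the handle.} The ambient dimension is at least $73d$, and the spine of $V$ has dimension at most $35d$. So both $\partial V\to V$ and the inclusion of the closure of the complement of $V$ into $\T^d\times\R^N$ are $(38d-1)$-connected. By general position we may take the attaching map to be an embedding into $\partial V$. It extends over $\Theta\times D^e$ in $\T^d\times\R^N$, because $\R^d\times\R^N$ is contractible. By general position again, the extension can be taken to be an embedding in the closure of the complement of $V$ that meets $\partial V$ transversally, and only along its boundary.

Both $\Theta\times D^e$ and the ambient manifold are parallelizable. So the normal bundle of the embedding is stably trivial. Its rank exceeds $d$, so it is trivial. Let $V_i$ be the union of $V$, a tubular neighborhood of the embedding, and a collar.

\emph{Step 3: the function.} Put $G=|p|^2$ on $V_0$. Extend $G$ successively over each $V_i$, constant on $\partial V_i$, by the standard function of an elementary cobordism \cite[\S3]{Mi}, with $\Theta$ as a parameter. At each step the only new critical set is $\Theta\times\{0\}$. Near it, $G=\mathrm{const}-|\xi|^2+|\zeta|^2$ in product coordinates $\Theta\times\R^e\times\R^{e'}$.

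Since $E_r\simeq0$ and $\widetilde V_r$ is simply connected, $\widetilde V_r$ is contractible. Let $D\subset\R^N$ be a large ball, and let $U$ be the closure of $(\T^d\times D)\setminus V_r$. By general position both boundary components of $U$ carry its fundamental group $\Gamma$. By excision $H_*(\widetilde U,\partial\widetilde V_r)=0$, and duality gives the same for the other boundary component. So $U$ is an $h$-cobordism, hence a product. We can therefore extend $G$ over $U$ without critical points, and by $|p|^2$ near the outer boundary of $U$ and beyond it. This gives (G1).

\emph{Step 4: the position of the tori.} Each critical torus is parametrized by an embedding $\T^d\to\T^d\times\R^N$ that induces the identity on $\Gamma$. It is therefore homotopic to $q\mapsto(q,c_i)$, where the $c_i$ are any distinct points. Since $d+N\ge2d+2$, one compactly supported ambient isotopy moves all the tori to these positions. By uniqueness of tubular neighborhoods, a further isotopy supported near the tori arranges that
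\[
G(q,p)=\mathrm{const}+\mathcal Q_q(p-c_i)
\]
near $\T^d\times\{c_i\}$. Here $\mathcal Q_q$ is a family of nondegenerate quadratic forms of index $e_i$ whose negative bundle is trivial.

The space of such forms is homotopy equivalent to the Grassmannian of $e_i$-planes in $\R^N$. Since $N-e_i>d$ and the negative bundle is trivial, the map $q\mapsto\mathcal Q_q$ is null-homotopic. By homotopy lifting, $\mathcal Q_q=\mathcal Q\circ\tau(q)$ for a fixed form $\mathcal Q$ and a null-homotopic smooth map $\tau:\T^d\to GL_N^+(\R)$. The fibrewise linear map defined by $\tau$ is isotopic to the identity through tubular neighborhood maps. So near the torus it agrees with a diffeomorphism supported in a small neighborhood of the torus. After composing $G$ with the inverses of these diffeomorphisms, (G2) holds.
\end{proof}

\subsection{The counterexample}

\begin{thm}\label{thm:round}
Let $k\ge1$ and $n\ge216k+1$, and let $B\subset\R^n$ be diffeomorphic to a ball. There is a function $H$ on $\T^n\times B$ such that, for all small $\epsilon>0$, its time-$\epsilon$ map is a globally canonical diffeomorphism with linking number $1$ and at most
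\begin{equation}\label{eq:bound}
3024\,k^2\left(\tfrac34\right)^k2^n
\end{equation}
fixed points, all nondegenerate. If $B$ is the round unit ball, $H$ can be taken to be a polynomial in $p$ and a trigonometric polynomial in $q$.
\end{thm}

\begin{proof}
Put $d=3k$ and $N=n-1\ge72d$. Apply Proposition \ref{prop:real} to the filtration of Theorem \ref{thm:filt}. Since $26d$ is even, the indices of the critical tori of $G$ satisfy $\sum_i(-1)^{e_i}=1-1=0$. Proposition \ref{prop:mult} gives a function $H$ that satisfies (A1)--(A3), has $\deg H=1$, and has at most $336\,d^26^k\,2^{n-d}$ critical points. This number equals \eqref{eq:bound}. Now apply Lemma \ref{lem:flow}.

Suppose $B$ is the round unit ball. Since $H$ is independent of $q$ on the boundary, we can write
\[
H=h(p)+(1-|p|^2)H_1(q,p)
\]
with $h$ and $H_1$ smooth. Approximate $h$ in $C^2$ by a polynomial, and $H_1$ by a polynomial in $p$ and trigonometric polynomial in $q$. The new function has $\partial_qH=0$ on the boundary, so (A1) holds. For a close enough approximation, (A2), (A3), the degree and the number of critical points are unchanged.
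\end{proof}

For $k=56$ we have $3024\,k^2<9.5\cdot10^6$ and $(4/3)^k>9.9\cdot10^6$. So \eqref{eq:bound} is less than $2^n$, and this choice of $k$ is allowed for all $n\ge12097$. For large $n$ take $k=\lfloor(n-1)/216\rfloor$. Since $2(3/4)^{1/216}<1.998$, the bound \eqref{eq:bound} is then eventually less than $1.998^n$. This proves the first theorem of the introduction.

\appendix
\section{Counting cells}\label{app}

We use the notation of Section \ref{sec:filt} and two facts about $R=\Z[\Z^d]$, a Noetherian domain of Krull dimension $d+1$.
\begin{enumerate}
\item A finitely generated $R$-module $J$ with $\dim(J\otimes_R\kappa(\pp))\le r$ for all primes $\pp$ is generated by $r+d+1$ elements (Forster \cite{Fo}).
\item Finitely generated projective $R$-modules are free (Swan \cite{Sw}).
\end{enumerate}

\begin{lem}\label{lem:kill}
Let $E$ be a module such that each $H_i(E)$ is finitely generated over $R$, and $H_i(E)=0$ for $i<a$. Put $r(\pp)=b_a(E;\pp)$ and $c=\max_\pp r(\pp)+d+1$. Then $r(\pp)\ge r((0))$ for all $\pp$. Moreover, there is a map from a sum of $c$ cells of degree $a$ to $E$ whose cone $E'$ satisfies $H_i(E')=0$ for $i\le a$, and
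\[
b_{a+1}(E';\pp)=b_{a+1}(E;\pp)+c-r(\pp),\qquad b_i(E';\pp)=b_i(E;\pp)\quad(i\ge a+2).
\]
\end{lem}

\begin{proof}
We have $r(\pp)=\dim(H_a(E)\otimes_R\kappa(\pp))$, which is at least the generic rank $r((0))$. By (1), $H_a(E)$ has $c$ generators. By the Hurewicz theorem they are represented by a map from $c$ cells. The formulas follow from the long exact sequence with coefficients in $\kappa(\pp)$.
\end{proof}

\begin{lem}\label{lem:count}
Let $P$ be built from finitely many cells of degree at most $b$. Suppose that $H_i(P)=0$ for $i<a$, and that $b_i(P;\pp)\le\beta$ for all $i$ and $\pp$. Put $\ell=b-a+1$. Then $P$ can be built from at most $\ell(\ell\beta+2d+2)$ cells of degrees in $[a,b]$.
\end{lem}

\begin{proof}
Start with $P^{(a)}=P$. For $a\le i<b$, apply Lemma \ref{lem:kill} to $P^{(i)}$ in degree $i$, and call the cone $P^{(i+1)}$. Put $r_i=b_i(P^{(i)};\cdot)$, $c_i=\max r_i+d+1$, and $s_i=\max r_i-\min r_i$. Then
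\[
r_{i+1}(\pp)=b_{i+1}(P;\pp)+c_i-r_i(\pp).
\]
So $s_a\le\beta$ and $s_{i+1}\le s_i+\beta$. For $i<b$ it follows that
\[
\max r_{i+1}\le\beta+s_i+d+1\le\ell\beta+d+1 .
\]
Hence $c_i\le\ell\beta+2d+2$ for all $i\in[a,b]$.

The module $P^{(b)}$ is built from finitely many cells of degree at most $b$, and has no homology below degree $b$. So its only homology is in degree $b$ and is projective. By (2) this homology is free, and $P^{(b)}$ is a sum of $r_b\le c_b$ cells of degree $b$. These cells, together with those used in the earlier steps, give a filtration of $P$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar65} V. I. Arnold, \emph{Sur une propri\'et\'e topologique des applications globalement canoniques de la m\'ecanique classique}, C. R. Acad. Sci. Paris 261 (1965), 3719--3722.

\bibitem{ArP} V. I. Arnold (ed.), \emph{Arnold's Problems}, Springer and PHASIS, 2004.

\bibitem{BG} A. Banyaga and C. Gol\'e, \emph{A remark on a conjecture of Arnold: linked spheres and fixed points}, in Hamiltonian Systems and Celestial Mechanics, World Scientific, 1993.

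\bibitem{Ba} S. A. Barannikov, \emph{The framed Morse complex and its invariants}, Adv. Soviet Math. 21 (1994), 93--115.

\bibitem{BHS} H. Bass, A. Heller and R. G. Swan, \emph{The Whitehead group of a polynomial extension}, Publ. Math. IH\'ES 22 (1964), 61--79.

\bibitem{CZ} C. Conley and E. Zehnder, \emph{The Birkhoff--Lewis fixed point theorem and a conjecture of V. I. Arnold}, Invent. Math. 73 (1983), 33--49.

\bibitem{Da} M. Damian, \emph{On the stable Morse number of a closed manifold}, Bull. London Math. Soc. 34 (2002), 420--430.

\bibitem{EKMM} A. D. Elmendorf, I. Kriz, M. A. Mandell and J. P. May, \emph{Rings, Modules, and Algebras in Stable Homotopy Theory}, Amer. Math. Soc., 1997.

\bibitem{FG} A. Fonda and P. Gidoni, \emph{An avoiding cones condition for the Poincar\'e--Birkhoff theorem}, J. Differential Equations 262 (2017), 1064--1084.

\bibitem{FU} A. Fonda and A. J. Ure\~na, \emph{A higher dimensional Poincar\'e--Birkhoff theorem for Hamiltonian flows}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 34 (2017), 679--698.

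\bibitem{Fo} O. Forster, \emph{\"Uber die Anzahl der Erzeugenden eines Ideals in einem Noetherschen Ring}, Math. Z. 84 (1964), 80--87.

\bibitem{Go} C. Gol\'e, \emph{Symplectic Twist Maps: Global Variational Techniques}, World Scientific, 2001.

\bibitem{Hi} M. W. Hirsch, \emph{Differential Topology}, Springer, 1976.

\bibitem{IW} S. B. Iyengar and M. E. Walker, \emph{Examples of finite free complexes of small rank and small homology}, Acta Math. 221 (2018), 143--158.

\bibitem{Ke} M. Kervaire, \emph{Le th\'eor\`eme de Barden--Mazur--Stallings}, Comment. Math. Helv. 40 (1965), 31--42.

\bibitem{Mi} J. Milnor, \emph{Lectures on the $h$-Cobordism Theorem}, Princeton University Press, 1965.

\bibitem{OA} OpenAI, \emph{A nondegenerate counterexample to the Morse-number Arnold bound}, preprint, 2026, github.com/openai/math.

\bibitem{SX} S. Schecter and G. Xu, \emph{Morse theory for Lagrange multipliers and adiabatic limits}, J. Differential Equations 257 (2014), 4277--4318; arXiv:1211.3028.

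\bibitem{Sw} R. G. Swan, \emph{Projective modules over Laurent polynomial rings}, Trans. Amer. Math. Soc. 237 (1978), 111--120.

\bibitem{Th} R. W. Thomason, \emph{The classification of triangulated subcategories}, Compositio Math. 105 (1997), 1--27.

\bibitem{Wa} C. T. C. Wall, \emph{Finiteness conditions for CW-complexes}, Ann. of Math. 81 (1965), 56--69.

\end{thebibliography}

\end{document}
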